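\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\V}{\mathcal V}
\newcommand{\tV}{\widetilde V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SE}{SE}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
{\Large Ground States of Generic Chains are Objective Structures}\\[0.5cm]
Claude. Autonomous unpublished manuscript
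\end{center}

\begin{abstract}
We consider chains of identical monomers in $\R^3$ with a frame indifferent, confining site potential of finite range along the chain. We prove that for an open and dense set of potentials in the $C^2$ topology the ground state is a helical objective structure. No symmetry is imposed on the competing configurations, and no convexity or smallness on the potential. The ground state is unique and linearly stable, and finite minimizers approach it exponentially away from a bounded number of defects. For a residual set of potentials it has no translational symmetry. By way of application we show that the ground state of a Frenkel--Kontorova chain in any dimension is commensurate for an open and dense set of $C^2$ substrate potentials. This is the $C^2$ version of Ma\~n\'e's conjecture for twist maps.
\end{abstract}

\noindent 2020 {\em Mathematics Subject Classification}. 70C20, 74Kxx, 82D60, 37J51.

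\noindent {\em Key words and phrases.} Objective structures, crystallization, helices, stability, generic ground states.

\tableofcontents

\section{Introduction}

Long molecules built from identical units tend to be helices. The classical explanation goes back to Crane \cite{Crane} and to Pauling, Corey and Branson \cite{PCB}: if each unit is attached to the next one in the same way, then the chain is generated by a screw motion. James \cite{James06} placed this observation in a general theory. He called a set of molecules an \emph{objective structure} if corresponding atoms see the same environment up to a rigid motion. Crystals, nanotubes and viral tails all belong to this class.

The classical explanation assumes what one would like to derive. The units are identical, but competing interactions may well prefer to attach them in ever changing ways. Why minimizing the energy should produce objective structures is the form that the crystallization problem takes in this setting, cp.\ \cite{James18}.

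Schmidt and Steinbach \cite{SS,SSKorn} have developed a linear stability theory for objective structures. It decides whether the second variation of the energy is coercive, and in several cases it yields local minimality. For wide zigzag carbon nanotubes, local minimality is proved in \cite{FMPS}. These results start from a given structure and compare it with nearby configurations.

Global minimality is known for particular classes of potentials. We mention \cite{Ventevogel,GR} in one dimension, \cite{Theil} in two, \cite{FT} in three, and the recent announcement \cite{MS} on Coulomb interactions in the plane. One can also design a potential for a prescribed finite configuration \cite{CK}. Much less is known about typical potentials, and Blanc and Lewin \cite{BL} single out the lack of a generic class for which crystallization can be proved. If every site of a chain has only finitely many states, a periodic ground state exists \cite{RS}. For continuous positions this fails, and small oscillatory perturbations can destroy periodicity even on the line \cite{HR}.

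The main objective of this paper is to settle the question for generic chains. We fix the number of atoms in a monomer and the range of the interaction, and we admit all confining, frame indifferent $C^2$ site potentials. Theorem~\ref{thm:main} states that for an open and dense set of them the ground state is a helical objective structure, whose repeating molecule consists of finitely many monomers. For a residual set the screw angle is an irrational multiple of $\pi$. Thus the typical ground state is an objective structure but is not periodic. By Theorem~\ref{thm:properties} it is also stable in the sense of \cite{SS}, and it describes the minimizers of long finite chains.

In internal coordinates a helix is a periodic sequence. This connects the problem with a conjecture of Ma\~n\'e \cite{Mane}, according to which the action minimizing measure of a generic Lagrangian is carried by a periodic orbit. In the $C^2$ topology the conjecture is a theorem on surfaces \cite{CFR,Con24}. In higher dimensions the results known to us require hyperbolicity of the minimizing set \cite{Con24} or additional regularity of a critical subsolution \cite{FR}. The corresponding statement for Lipschitz observables over expanding maps is due to Contreras \cite{Con16}, see also \cite{HLMXZ}. Our method needs no hyperbolicity and works in any dimension. In Theorem~\ref{thm:FK} it gives the $C^2$ conjecture for twist maps, with perturbations by on-site potentials only. To our knowledge this is new in dimensions greater than one.

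The proofs for expanding maps rest on a theorem of Bressaud and Quas \cite{BQ}. It supplies periodic orbits of period $n$ whose excess energy is smaller than any power of $1/n$. A chain need not have such approximations, as Example~\ref{ex:rotation} shows. Our main observation is that they can be created. The cost of closing up a configuration is paid once per period, whereas a penalty on the distance from that configuration acts at every site. A $C^2$-small penalty therefore improves the best available approximation by a factor of order $n$, and this gain can be iterated (Proposition~\ref{prop:bootstrap}).

The other steps adapt known ideas. Penalizing the distance from a periodic approximation was used by Morris \cite{Morris} to lower the entropy. The splitting argument of Lemma~\ref{lem:separation} is taken from Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ}. That a periodic orbit can be made optimal when its excess is small compared with its separation goes back to Yuan and Hunt \cite{YH} and Contreras \cite{Con16}. In Proposition~\ref{prop:locking} we replace the expansion used there by convexity, which we obtain from a Bloch wave test. All proofs are given in full.

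\section{Objective structures and chains}

In this section we describe helical structures and introduce the coordinates in which the energy will be studied.

\subsection{Helical structures}

Let $\SE(3)$ be the group of proper rigid motions $g\colon y\mapsto Ay+b$. Each of them is a rotation by an angle $\alpha$ about some axis, followed by a translation by $a$ along that axis. The functions
\begin{align*}
t(g)&:=\tr A=1+2\cos\alpha,\\
p(g)&:=b\cdot(A_{32}-A_{23},\,A_{13}-A_{31},\,A_{21}-A_{12})=2a\sin\alpha
\end{align*}
are invariant under conjugation in $\SE(3)$. If $p(g)\ne0$, then $g$ generates an infinite discrete group.

\begin{Definition}
An \emph{objective (molecular) structure} is a union of finitely many orbits of a discrete group of Euclidean isometries. We call it \emph{helical} if the group can be chosen to be generated by one $g\in\SE(3)$ with $p(g)\neq0$.
\end{Definition}

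\subsection{Internal coordinates}

A \emph{chain} is a map $y\colon\Z\to\R^3$ such that no three consecutive atoms lie on a line. Two, three and four consecutive atoms define a bond length $\lambda>0$, a bond angle $\vartheta\in(0,\pi)$ and an oriented dihedral angle $\varphi\in\T:=\R/2\pi\Z$, respectively. We use $\log\lambda$, $\cot\vartheta$ and $\varphi$ as \emph{internal coordinates}.

Each atom is a real analytic function of the three preceding atoms and of three internal coordinates. Hence these coordinates can be prescribed freely, and they determine the chain up to a unique element of $\SE(3)$. The same is true for finite pieces with at least three atoms.

We fix integers $q\ge1$ and $\ell\ge q+3$. The $j$th \emph{monomer} consists of $y_{qj+1},\dots,y_{qj+q}$, and the $j$th \emph{window} consists of $y_{qj+1},\dots,y_{qj+\ell}$. Let $x_j\in Q:=(\R^2\times\T)^q$ collect the internal coordinates whose first atom belongs to the $j$th monomer. Up to a proper rigid motion, the $j$th window is then described by
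\begin{equation}\label{eq:window}
w_j(x):=(x^i_{j+k})_{1\le i\le m,\ 0\le k\le r_i}.
\end{equation}
Here $m=3q$, and the integers $r_i\ge0$ depend only on $q$ and $\ell$. They satisfy $r:=\max_ir_i\ge1$. The coordinates common to $w_{j-1}(x)$ and $w_j(x)$ form the \emph{overlap}
\[
s_j(x):=(x^i_{j+k})_{1\le i\le m,\ 0\le k<r_i}.
\]
Thus $w_j(x)$ contains $x_j$ and the two overlaps $s_j(x)$ and $s_{j+1}(x)$.

More generally, $Q$ may be any product of $m$ lines and circles, with any $r_i\ge0$ such that $r\ge1$. We refer to this as the \emph{general setting}. Windows and overlaps carry the flat product distance $d$. For a displacement $\xi\colon\Z\to\R^m$ we define $w_j(\xi)$ by \eqref{eq:window} and write $|w_j(\xi)|$ for its Euclidean norm.

A \emph{cycle} is a sequence $O\colon\Z\to Q$ together with a period $n\in\N$. It is \emph{$\gamma$-separated} if $s_1(O),\dots,s_n(O)$ have mutual distances at least $\gamma$. It is \emph{simple} if these overlaps are distinct, and then $n$ is its least period. We write $d(w,O):=\min_jd(w,w_j(O))$.

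\begin{Lemma}\label{lem:helix}
Let $y$ be a chain whose internal coordinates have period $n$. Then $y_{i+qn}=gy_i$ for all $i$ and a unique $g\in\SE(3)$.
\begin{enumerate}
\item The numbers $t(g)$ and $p(g)$ are non-constant real analytic functions of $(x_1,\dots,x_n)\in Q^n$.
\item If $p(g)\ne0$, the atoms form a helical objective structure. If moreover $\alpha\notin\pi\mathbb Q$, this structure is not invariant under any nonzero translation.
\end{enumerate}
\end{Lemma}

\begin{proof}
The chains $y$ and $y_{\cdot+qn}$ have the same coordinates, which gives $g$. It depends analytically on the coordinates once the first three atoms are placed in a standard position. For $y_i=(\cos i\beta,\sin i\beta,i)$ with $0<\beta<\pi$ we have $t(g)=1+2\cos(qn\beta)$ and $p(g)=2qn\sin(qn\beta)$. This proves the first claim.

If $p(g)\neq0$, the structure is the union of the orbits of $y_1,\dots,y_{qn}$. It is locally finite and lies in a cylinder, so any translational symmetry is parallel to the axis. Some atom lies off the axis. If $\alpha\notin\pi\mathbb Q$ and there were such a symmetry, translates of the orbit of this atom would give infinitely many atoms in a bounded set.
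\end{proof}

\section{Energy, ground states and stability}

\subsection{Configurational energy}

\begin{Definition}
A \emph{site potential} is a real function $V$ of the $\ell$ atoms of a window with the following properties.
\begin{enumerate}
\item[(H1)] \emph{Frame indifference.} $V$ is invariant under $\SE(3)$, and so is a function of $w_j(x)$.
\item[(H2)] \emph{Smoothness.} $V$ is twice continuously differentiable.
\item[(H3)] \emph{Confinement.} In internal coordinates, the sublevel sets of $V$ are compact.
\end{enumerate}
In the general setting, a site potential is a function of the window that satisfies (H2) and (H3). We denote the set of site potentials by $\V$.
\end{Definition}

Condition (H3) says that the energy blows up when a bond length or a bond angle degenerates. We put $\|h\|:=\sup(|h|+|Dh|+|D^2h|)$ and give $\V$ the topology defined by the distances $\|V-V'\|\in[0,\infty]$. It is a disjoint union of affine Banach spaces, so residual subsets are dense. The perturbations that we construct are smooth and constant outside a compact set.

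The energy of $N$ consecutive sites is
\[
E_N(x):=\sum_{j=1}^NV(w_j(x)).
\]
The \emph{mean energy} of a cycle $O$ of period $n$ is $E_n(O)/n$. The infimum of all mean energies is denoted by $e(V)$. Note that $|e(V)-e(V')|\le\|V-V'\|$.

\begin{Definition}\label{def:cryst}
Let $P$ be a simple cycle and $\Delta_P(w):=\min\{1,d(w,P)\}$. We say that $V$ \emph{crystallizes in} $P$ if $P$ has mean energy $e(V)$ and there are $\kappa,C>0$ such that
\begin{equation}\label{eq:cryst}
E_N(x)\ge N\,e(V)+\kappa\sum_{j=1}^N\Delta_P(w_j(x))^2-C
\end{equation}
for all $N\in\N$ and all $x\colon\Z\to Q$. We then call $P$ the \emph{ground state} of $V$.
\end{Definition}

The inequality is global: $x$ is not required to be periodic or close to $P$.

\subsection{Main results}

\begin{Theorem}\label{thm:main}
Let $q\ge1$ and $\ell\ge q+3$. There is an open and dense set $\mathcal U\subset\V$ such that every $V\in\mathcal U$ crystallizes in a cycle whose atoms form a helical objective structure. For all $V$ in a residual subset of $\mathcal U$, this structure has no translational symmetry.
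\end{Theorem}

The core of this result does not refer to the geometry of $\R^3$.

\begin{Theorem}\label{thm:general}
In the general setting, there is an open and dense subset of $\V$ each of whose elements crystallizes in a cycle.
\end{Theorem}

The next theorem lists what Definition~\ref{def:cryst} implies.

\begin{Theorem}\label{thm:properties}
Suppose that $V$ crystallizes in $P$, which has period $n$.
\begin{enumerate}
\item \emph{Uniqueness.} Every shift invariant probability measure on $Q^\Z$ with expected site energy $e(V)$ is carried by the shifts of $P$. In particular, these are the only periodic sequences of mean energy $e(V)$.
\item \emph{Stability.} For every displacement $\xi$ of period $L\in n\N$,
\[
\frac{d}{dt}\Big|_{t=0}E_L(P+t\xi)=0
\quad\text{and}\quad
\frac{d^2}{dt^2}\Big|_{t=0}E_L(P+t\xi)\ge2\kappa\sum_{j=1}^L|w_j(\xi)|^2 .
\]
\item \emph{Finite chains.} There is a constant $M$ with the following property. For every $N$ and every minimizer $x$ of $E_N$, there is a set $D\subset\{1,\dots,N\}$ with at most $M$ elements such that
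\[
\Delta_P(w_j(x))\le M\exp\bigl(-\dist(j,D)/M\bigr)\qquad\text{for }1\le j\le N.
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}\label{rem:scope}
\begin{enumerate}
\item Let $g$ be the screw motion of the ground state. A displacement of the atoms that is equivariant under a power of $g$ induces a periodic $\xi$. The number $|w_j(\xi)|$ is comparable to the distance of this displacement, restricted to the $j$th window, from the infinitesimal rigid motions. Hence part 2 is the condition $\lambda_{\rm a}>0$ of \cite{SS}, for a structure with $qn$ atoms per site.
\item In \cite{SS} the potentials are also invariant under reflections. This case is covered when the monomers have a fixed handedness. Restrict one dihedral angle of each monomer to $(0,\pi)$ and use its cotangent as a coordinate. Then (H1) is equivalent to $V$ being the restriction of a potential that is invariant under all isometries, and the proofs are unchanged.
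\item We do not prove genericity within the smaller classes of achiral chains, of reversible chains or of pair potentials, nor in the $C^k$ topology with $k>2$. As in the finite range models of \cite{SS}, the labels decide which atoms interact. Contacts between distant parts of the chain are therefore not modelled. The method is specific to structures that extend in one direction.
\end{enumerate}
\end{Remark}

\section{Examples and applications}

\subsection{Example: a chain of atoms}

The first example shows that an exceptional set cannot be avoided in Theorem~\ref{thm:main}.

\begin{Example}\label{ex:rotation}
Let $q=1$ and $\ell=5$. A window contains four bond lengths, three bond angles and two dihedral angles. Let $\omega/2\pi$ be the golden mean and
\[
V=\sum_{k=1}^4(\log\lambda_k)^2+\sum_{k=1}^3\cot^2\vartheta_k+1-\cos(\varphi_2-\varphi_1-\omega).
\]
Then $e(V)=0$. The chains of zero energy have the dihedral angles $\varphi_0+j\omega$, and none of them has periodic internal coordinates. Since $\dist(n\omega,2\pi\Z)\ge c/n$ for some $c>0$, every cycle of period $n$ has $E_n\ge c'n^{-3}$ for some $c'>0$. So the approximation of ground states by cycles is only of polynomial quality.
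\end{Example}

The second example shows that the size of the repeating molecule cannot be bounded.

\begin{Example}
Let $O$ be any simple cycle, of period $n$. Let $V_0\ge0$ be a site potential that vanishes on the windows of $O$. Proposition~\ref{prop:locking} below yields nonempty open sets of potentials, arbitrarily close to $V_0$, whose ground states have least period $n$.
\end{Example}

\subsection{Application: a chain on a periodic substrate}

In the Frenkel--Kontorova model the particles $x_j\in\R^m$ interact with their neighbors through $W(x_j,x_{j+1})$, and with a substrate through a $\Z^m$-periodic potential $U$. We take the windows $(x_j,x_{j+1})$ and the overlaps $x_j$ modulo simultaneous integer translations. A cycle of period $n$ is now a sequence with $O_{j+n}=O_j+k$ for some $k\in\Z^m$. With these conventions Definition~\ref{def:cryst} applies. Here it is enough to perturb the substrate.

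\begin{Theorem}\label{thm:FK}
Let $m\in\N$ and let $W\in C^2(\R^m\times\R^m)$ satisfy the following conditions.
\begin{enumerate}
\item $W(x+k,y+k)=W(x,y)$ for all $k\in\Z^m$.
\item $W(x,y)\to\infty$ as $|x-y|\to\infty$.
\item For every $x$, the map $y\mapsto\partial_1W(x,y)$ is injective and has an invertible differential.
\end{enumerate}
Then for an open and dense set of $U\in C^2(\R^m/\Z^m)$, the potential $V(x,y)=W(x,y)+U(x)$ crystallizes in a cycle.
\end{Theorem}

The hypotheses hold for $W(x,y)=\frac12|y-x-a|^2$ with any $a\in\R^m$. They also hold for the generating function of any exact symplectic twist map of $T^*(\R^m/\Z^m)$, provided it is superlinear. In this case we may add any linear function of $y-x$, that is, prescribe a cohomology class. For generic $U$ the action minimizing measure is thus unique and carried by one periodic orbit, and the second variation along this orbit is coercive. We make no claim here about flows in continuous time.

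\section{Proofs}

We work in the general setting. We fix $V_0\in\V$ and consider potentials with $\|V-V_0\|\le1$. Unless stated otherwise, $C\geq 1$ denotes constants that depend only on $V_0$, $Q$ and the $r_i$. In particular they do not depend on $V$ or on the period of any cycle. We write $w_j$ and $s_j$ when the sequence is clear. The \emph{excess} of a cycle $O$ of period $n$ is
\[
c_V(O):=E_n(O)-n\,e(V)\ge0 .
\]

\subsection{The reduced energy}

We first subtract a null Lagrangian that makes the site energy nonnegative. This device is standard, cp.\ \cite{CG}. We need no regularity of the function $u$ that appears in it.

\begin{Lemma}\label{lem:reduced}
There is a function $u$ of the overlap with $|u|\le C$ such that
\[
\tV(w_j):=V(w_j)-e(V)+u(s_j)-u(s_{j+1})\ge0
\]
for every window. Consequently $c_V(O)=\sum_{j=1}^n\tV(w_j(O))$ for every cycle. All windows with $\tV\le1$ lie in a compact set $K$ that depends only on $V_0$.
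\end{Lemma}

\begin{proof}
Clearly $|e(V)|\le C$. We claim that every finite string of consecutive windows satisfies
\begin{equation}\label{eq:string}
\sum_{j=a}^b\bigl(V(w_j)-e(V)\bigr)\ge-C .
\end{equation}
Removing windows with $V\ge e(V)$ from the two ends does not increase the sum. By (H3) we may therefore assume that $w_a$ and $w_b$ lie in a fixed compact set. Set those coordinates of $x_a,\dots,x_{b+r}$ which do not occur in the string equal to zero, and repeat this block periodically. The resulting cycle has $r$ additional windows. Each of their coordinates is zero or occurs in $w_a$ or $w_b$, so their energy is at most $C$. Since the excess of the cycle is nonnegative, \eqref{eq:string} follows.

Let $u(s)$ be the infimum of the left hand side of \eqref{eq:string} over all strings with $s_{b+1}=s$, the empty string included. Then $-C\le u\le0$. A string ending in $s_j$ can be prolonged by $w_j$, so $u(s_{j+1})\le u(s_j)+V(w_j)-e(V)$. The last assertion follows from $\tV\ge V_0-C$.
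\end{proof}

\begin{Lemma}\label{lem:quadratic}
Let $x$ be a sequence with $\tV(w_j)\le1$ for $|j|\le r$. Then every window $w$ with $d(w,w_0)\le1$ satisfies
\[
\tV(w)\le2\sum_{|j|\le r}\tV(w_j)+C\,d(w,w_0)^2 .
\]
\end{Lemma}

\begin{proof}
For displacements $\xi$ of the coordinates in $w_0$, let $F(\xi):=\sum_{|j|\le r}\tV(w_j(x+\xi))\ge0$. The terms with $u$ add up to $u(s_{-r})-u(s_{r+1})$, which does not depend on $\xi$. Hence $F$ is $C^2$, and $|D^2F|\le C$ for $|\xi|\le1$. Choose $\xi$ with $w_0(x+\xi)=w$ and $|\xi|=d(w,w_0)$. Then
\[
\tV(w)\le F(\xi)\le F(\xi)+F(-\xi)\le2F(0)+C|\xi|^2.\qedhere
\]
\end{proof}

It follows that the cost of closing up a configuration is quadratic in the mismatch.

\begin{Lemma}\label{lem:closing}
There is $\delta_0>0$, depending only on $m$ and $r$, with the following property. Let $x$ be a sequence and $a<b$. Suppose that $d(s_a,s_b)\le\delta_0$ and that $\tV(w_j)\le1$ for $a-r\le j\le b+r$. Then the cycle $O$ of period $b-a$ that repeats $x_a,\dots,x_{b-1}$ satisfies
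\[
c_V(O)\le C\Bigl(\,\sum_{j=a-r}^{b+r}\tV(w_j)+d(s_a,s_b)^2\Bigr).
\]
\end{Lemma}

\begin{proof}
Let $n=b-a$ and $\delta=d(s_a,s_b)$. For $b\le k<b+r_i$, the coordinates $x^i_k$ and $x^i_{k-n}$ differ by at most $\delta$. Applying this at most $r$ times shows that $O^i_k$ and $x^i_k$ differ by at most $r\delta$.

Thus $w_j(O)=w_j(x)$ for $a\le j<b-r$. For the at most $r$ remaining indices $j\in[a,b)$ we have $d(w_j(O),w_j(x))\le C\delta$. We apply Lemma~\ref{lem:quadratic} to these windows and sum.
\end{proof}

\subsection{Creating good periodic approximations}

The following proposition is the key step.

\begin{Proposition}\label{prop:bootstrap}
For every integer $k\ge0$ and every $\delta\in(0,1)$ there are a potential $V$ and a cycle $O$, of some period $n$, such that
\[
\|V-V_0\|\le\delta\qquad\text{and}\qquad c_V(O)\le\delta\,n^{-k}.
\]
Moreover, $V-V_0$ is a smooth function of the first overlap of the window.
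\end{Proposition}

\begin{proof}
We use induction on $k$. For $k=0$ we take $V=V_0$. Let $\rho>0$ be small. Choose $L$ so large that among any $L$ windows in $K$, two are within distance $\rho$ of each other. There are cycles on which the mean of $\tV$ is arbitrarily small. By averaging, such a cycle contains $L+2r$ consecutive windows with $\sum\tV\le\rho^2$. Lemma~\ref{lem:closing} gives a cycle with excess at most $C\rho^2$.

Suppose that the assertion holds for $k$. Let $V$, $O$ and $n$ be as in the statement, for a small $\delta$. We set
\[
\eps:=\sqrt\delta\qquad\text{and}\qquad\rho^2:=4\sqrt\delta\,n^{-k-1},
\]
so that $c_V(O)/n\le\eps\rho^2/4$. Among the overlaps of $O$, choose a maximal family $z_1,\dots,z_\nu$ with mutual distances larger than $\rho$. Then $\nu\le n$. Fix a smooth $\psi\colon\R\to[0,1]$ with $\psi=0$ on $(-\infty,1]$ and $\psi=1$ on $[4,\infty)$, and define
\[
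h(s):=\rho^2\prod_{\mu=1}^\nu\psi\bigl(d(s,z_\mu)^2/\rho^2\bigr).
\]
This function is nonnegative and vanishes on the overlaps of $O$. It equals $\rho^2$ outside the balls $B_\mu$ of radius $2\rho$ about the $z_\mu$. Each point lies in at most $C$ of these balls, so $\|h\|\le C$.

Let $V'(w_j):=V(w_j)+\eps h(s_j)$. Then $\|V'-V_0\|\le C\sqrt\delta\le1$. Testing with $O$ gives
\[
e(V')\le e(V)+\eps\rho^2/4 .
\]
Let $\tau>0$, and let $x$ be a cycle whose mean energy for $V'$ is at most $e(V')+\tau$. Its mean energy for $V$ is at least $e(V)$. Hence the mean of $\eps h(s_j)$ is at most $\eps\rho^2/4+\tau$. For small $\tau$, at most one third of the overlaps of $x$ therefore lie outside $\bigcup_\mu B_\mu$. Moreover, the mean of the reduced energy $\tV'$ along $x$ is at most $\tau$.

Now let $i$ run through one period of $x$, and consider two conditions.
\begin{itemize}
\item[(a)] Fewer than $n$ of the $2n$ overlaps $s_i,\dots,s_{i+2n-1}$ lie outside $\bigcup_\mu B_\mu$.
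\item[(b)] $\sum_{j=i-r}^{i+2n+r}\tV'(w_j)\le\rho^2$.
\end{itemize}
By Markov's inequality, (a) fails for a fraction of at most $2/3$ of the indices $i$. Condition (b) fails for a fraction of at most $(2n+2r+1)\tau/\rho^2$. So for small $\tau$ some $i$ satisfies both.

By (a), at least $n+1$ of these overlaps lie in the $\nu\le n$ balls. Two of them, $s_a$ and $s_b$, lie in the same ball. Then $d(s_a,s_b)\le4\rho$, and $n':=b-a$ satisfies $0<n'<2n$. By (b) and Lemma~\ref{lem:closing}, applied to $V'$, there is a cycle $O'$ of period $n'$ with
\[
c_{V'}(O')\le C\rho^2\le C\,2^{k+1}\sqrt\delta\;(n')^{-k-1}.
\]
Since $\delta$ can be taken arbitrarily small, this is the assertion for $k+1$.
\end{proof}

Next we pass to a cycle whose excess is small compared with its separation.

\begin{Lemma}\label{lem:separation}
For all $\eta,\delta\in(0,1)$ there are a potential $V$, a number $\gamma\in(0,\delta]$ and a $\gamma$-separated cycle $O$ such that
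\[
\|V-V_0\|\le\delta\qquad\text{and}\qquad c_V(O)<\eta\gamma^2 .
\]
Again $V-V_0$ is a smooth function of the first overlap.
\end{Lemma}

\begin{proof}
Let $k$ be an integer to be fixed below, and let $0<\delta'<\eta\min\{\delta,\delta_0\}^2$. Take $V$ from Proposition~\ref{prop:bootstrap}, applied with $k$ and $\delta'$. Among the cycles with $c_V(O)\le\delta'n^{-k}$, choose one whose period $n$ is smallest.

Suppose that $\eta\,d(s_a,s_b)^2\le c_V(O)$ for some $a\not\equiv b$ modulo $n$. By periodicity we may assume $0<b-a\le n/2$. The sum in Lemma~\ref{lem:closing} is at most $(2r+2)c_V(O)$. So that lemma gives a cycle $O'$ of period $b-a$ with
\[
c_V(O')\le C(1+\eta^{-1})\,c_V(O).
\]
The constant does not depend on $V$ or $k$. We can therefore fix $k$ in advance so that $2^k\ge C(1+\eta^{-1})$. Then $c_V(O')\le\delta'(n/2)^{-k}\le\delta'(b-a)^{-k}$, which contradicts the choice of $n$.

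Thus $c_V(O)<\eta\,d(s_a,s_b)^2$ whenever $a\not\equiv b$. Also $c_V(O)\le\delta'<\eta\delta^2$. We let $\gamma$ be the minimum of $\delta$ and of all these distances.
\end{proof}

\subsection{From approximate to exact ground states}

Fix a smooth nondecreasing function $\chi$ such that $\chi(t)=t$ for $t\le1/16$ and $\chi$ is constant for $t\ge1/5$. For a $\gamma$-separated cycle $O$ with $\gamma\le1$ we define
\begin{equation}\label{eq:h}
h(w):=\gamma^2\chi\bigl(d(w,O)^2/\gamma^2\bigr).
\end{equation}
The windows of $O$ have mutual distances at least $\gamma$. Hence $h$ is smooth and $\|h\|\le C$.

\begin{Proposition}\label{prop:locking}
For every $\eps\in(0,1)$ there are $\eta,\delta\in(0,1/2)$ with the following property. Let $O$ be a $\gamma$-separated cycle of period $n$, where $0<\gamma\le\delta$, and consider the open set
\[
\mathcal O:=\{V:\ \|V-V_0\|<2\delta,\ c_V(O)<\eta\gamma^2\}.
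\]
For every $V\in\mathcal O$, the potential $V+\eps h$ crystallizes in a cycle $P(V)$ of period $n$. The map $P\colon\mathcal O\to Q^n$ is continuous and open.
\end{Proposition}

\begin{proof}
We use an auxiliary constant $\theta\in(0,1/8)$. The constants are chosen in the following order. First $\theta^2$ is small compared with $\eps$, then $\eta$ is small compared with $\eps\theta^2$, and finally $\delta$ is small. Let $V\in\mathcal O$, and write $c=c_V(O)$ and $e=e(V)$.

\smallskip
\emph{Step 1: Convexity near $O$.} For $l\in\N$ let $\mathcal C_l$ be the convex set of displacements $\xi$ of period $ln$ with $|\xi_j|\le\gamma$ for all $j$. We write $|\xi|_2^2=\sum_{j=1}^{ln}|\xi_j|^2$ and
\[
\Phi(\xi):=E_{ln}(O+\xi)-ln\,e .
\]
Then $\Phi\ge0$ and $\Phi(0)=lc$. The windows of $O$ lie in $K$. The function $D^2V_0$ is uniformly continuous near $K$, and $\|V-V_0\|<2\delta$. For small $\delta$ it follows that, uniformly in $l$, $O$ and $V$,
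\begin{equation}\label{eq:osc}
|D^2\Phi(\xi)-D^2\Phi(0)|\le\eta\qquad\text{for }\xi\in\mathcal C_l
\end{equation}
in the operator norm.

The symmetric matrix $D^2\Phi(0)$ commutes with the shift by $n$. So its lowest eigenvalue $\Lambda$ has a complex eigenvector $\zeta$ with $\zeta_{j+n}=z\zeta_j$ and $|z|=1$. We normalize it by $\sum_{j=1}^n|\zeta_j|^2=\gamma^2$. The four displacements $\pm\operatorname{Re}\zeta$ and $\pm\operatorname{Im}\zeta$ then lie in $\mathcal C_l$. Adding the four values of $\Phi$ and using Taylor's formula, we obtain
\[
0\le4lc+(\Lambda+\eta)\,l\gamma^2 .
\]
Thus $\Lambda\ge-5\eta$. By \eqref{eq:osc}, $D^2\Phi\ge-6\eta$ on $\mathcal C_l$. Since $\sum_{j=1}^{ln}|w_j(\xi)|^2\ge|\xi|_2^2$, the function
\[
\Psi(\xi):=\Phi(\xi)+\eps\sum_{j=1}^{ln}|w_j(\xi)|^2
\]
satisfies $D^2\Psi\ge\eps$ on $\mathcal C_l$.

Let $\xi^*$ be the minimizer of $\Psi$ on $\mathcal C_1$. From $\eps|\xi^*|_2^2\le\Psi(\xi^*)\le\Psi(0)=c$ we get $|w_j(\xi^*)|<\gamma/8$ for all $j$. So $\xi^*$ is an interior critical point. The equations for a critical point are the same at each site for all $l$, so $\xi^*$ is also critical on every $\mathcal C_l$.

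Put $P:=O+\xi^*$. This cycle is simple. Its mean energy for $V+\eps h$ is $e+\beta$, where $0\le\beta\le c/n\le\eta\gamma^2$. By convexity,
\begin{equation}\label{eq:convex}
\Psi(\xi)\ge ln\beta+\tfrac\eps2|\xi-\xi^*|_2^2\qquad\text{for }\xi\in\mathcal C_l .
\end{equation}

\smallskip
\emph{Step 2: A calibration.} Let $\kappa:=\min\{\eps/(2r+2),\eta\gamma^2\}$ and
\[
G(w):=\tV(w)+\eps h(w)-\beta-\kappa\Delta_P(w)^2 .
\]
Suppose that $\xi$ has period $ln$ and $|w_j(\xi)|<\gamma/4$ for all $j$. Then $h(w_j(O+\xi))=|w_j(\xi)|^2$. Moreover, $\sum_j\Delta_P(w_j(O+\xi))^2\le(r+1)|\xi-\xi^*|_2^2$. So \eqref{eq:convex} gives
\begin{equation}\label{eq:tube}
\sum_{j=1}^{ln}G(w_j(O+\xi))\ge0 .
\end{equation}
For an arbitrary window we use only the estimate
\begin{equation}\label{eq:lower}
\tV(w)+\eps h(w)\ge C^{-1}\eps\min\{d(w,O),\gamma\}^2-\eta\gamma^2 ,
\end{equation}
which is immediate from \eqref{eq:h}. Call $w$ \emph{close} if $d(w,O)\le\theta\gamma$, and \emph{far} if $d(w,O)\ge\gamma/4$. By \eqref{eq:lower} and the choice of $\eta$,
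\begin{equation}\label{eq:far}
G(w)\ge0\ \text{ if $w$ is not close},\qquad G(w)\ge C^{-1}\eps\gamma^2\ \text{ if $w$ is far}.
\end{equation}

\smallskip
\emph{Step 3: Strings without far windows.} Let $w_a,\dots,w_b$ be consecutive windows of a sequence $x$, none of which is far. We claim that
\begin{equation}\label{eq:run}
\sum_{j=a}^bG(w_j)\ge-C(\theta^2+\eta)\gamma^2 .
\end{equation}
By \eqref{eq:far} we may assume that $w_a$ and $w_b$ are close.

Suppose that $w_j$ is within $\gamma/4$ of $w_i(O)$ and $w_{j+1}$ is within $\gamma/4$ of $w_{i'}(O)$. Then $d(s_{i+1}(O),s_{i'}(O))<\gamma$, and so $i'\equiv i+1$ modulo $n$. After a shift of the indices of $x$ we therefore have $x=O+\xi$ on all coordinates of the string, with $|w_j(\xi)|<\gamma/4$ for $a\le j\le b$.

Choose $l$ such that $2r\le ln-(b-a+1)<2r+n$. Set $\xi=0$ on the remaining coordinates of the sites $a,\dots,a+ln-1$, and continue with period $ln$. The added windows are of three kinds. In the first $r$ of them, only coordinates from $w_b$ are displaced. In the last $r$, only coordinates from the next copy of $w_a$ are displaced. The others, of which there are fewer than $n$, are consecutive windows of $O$.

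Windows of the first two kinds are within $\theta\gamma$ of the corresponding windows of $O$. By Lemma~\ref{lem:quadratic}, each of them has $G\le\tV+\eps h\le C(c+\theta^2\gamma^2)$. The sum of $G$ over the windows of the third kind is at most $c$. Now \eqref{eq:run} follows from \eqref{eq:tube}.

\smallskip
\emph{Step 4: Conclusion.} Let $x$ be arbitrary, and let $f$ be the number of far windows among $w_1,\dots,w_N$. The other windows form at most $f+1$ strings as in Step~3. By \eqref{eq:far} and \eqref{eq:run},
\[
\sum_{j=1}^NG(w_j)\ge f\,C^{-1}\eps\gamma^2-(f+1)\,C(\theta^2+\eta)\gamma^2\ge-C,
\]
since $\theta^2$ and $\eta$ are small compared with $\eps$. As $u$ is bounded, this means
\[
\sum_{j=1}^N(V+\eps h)(w_j)\ge N(e+\beta)+\kappa\sum_{j=1}^N\Delta_P(w_j)^2-C .
\]
Applying this to cycles and letting $N\to\infty$ shows that $e(V+\eps h)=e+\beta$. So $V+\eps h$ crystallizes in $P$.

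The unique minimizer $\xi^*$ depends continuously on $V$. The windows of $P$ are distinct. Using fixed cut-off functions around them, we can therefore add any small linear function to $\Psi$ near $\xi^*$ by a change of $V$ that is small in $\|\cdot\|$. In this way each point near $\xi^*$ can be made critical, and by convexity it is then the minimizer. Hence the map $P$ is open.
\end{proof}

\subsection{Generic crystallization}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $V_0\in\V$ and $\eps\in(0,1)$. Take $\eta$ and $\delta$ from Proposition~\ref{prop:locking}; we may assume $\delta\le\eps$. Lemma~\ref{lem:separation} provides $O$ and $\gamma$ for which $\mathcal O$ is not empty. Then $\mathcal O+\eps h$ is a nonempty open set of crystallizing potentials within distance $C\eps$ of $V_0$. The union $\mathcal U_0$ of all these sets, over all $V_0$ and $\eps$, is open and dense.
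\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:properties}]
For part 1, take expectations in \eqref{eq:cryst}, divide by $N$ and let $N\to\infty$. Almost surely, every window is then a window of $P$. Since $P$ is simple, the sequence is a shift of $P$.

For part 2, apply \eqref{eq:cryst} to $P+t\xi$ and let $N\to\infty$. For small $|t|$ we obtain
\[
E_L(P+t\xi)-E_L(P)\ge\kappa t^2\sum_{j=1}^L|w_j(\xi)|^2,
\]
and the claim follows. By taking long periods, we get the same conclusions for finitely supported $\xi$.

In part 3 the constants may depend on $V$. Choose $\delta_1\in(0,1)$ smaller than a quarter of the distances between the overlaps of $P$. By part 2 we can choose it so small that the second variation is at least $\kappa\sum_j|\xi_j|^2$ wherever the windows involved are within $\delta_1$ of the corresponding windows of $P$.

Let $x$ minimize $E_N$. Comparison with $P$ and \eqref{eq:cryst} give $\sum_{j=1}^N\Delta_P(w_j)^2\le C$. So the set $D$ that consists of $1$, $N$ and all $j$ with $\Delta_P(w_j)\ge\delta_1$ has a bounded number of elements. Between consecutive elements $a<b$ of $D$ we can write $x=P+\xi$ after a shift, as in Step~3 above.

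Let $I$ be an interval of sites whose $2r$-neighborhood lies in $(a,b)$. Let $I^+$ and $I^-$ arise from $I$ by adding, respectively removing, $r$ sites at each end. Write $\mu(I)=\sum_{j\in I}|\xi_j|^2$, and let $\xi^I$ equal $\xi$ on $I$ and zero elsewhere. Both $x$ and $P$ are critical with respect to the sites in $I$. Hence $H(\xi,\xi^I)=0$, where $H=\int_0^1D^2E_N(P+t\xi)\,dt$. The form $H$ is bounded and couples only sites at distance at most $r$. Therefore
\[
\kappa\,\mu(I^-)\le H(\xi^I,\xi^I)=-H(\xi-\xi^I,\xi^I)\le C\bigl(\mu(I^+)-\mu(I^-)\bigr),
\]
and so $\mu(I^-)\le\frac C{C+\kappa}\mu(I^+)$. We iterate this on nested intervals centered at $j$ and use $\mu\le C$. This gives the exponential bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $V\in\mathcal U_0$ the ground state is unique up to a shift, by Theorem~\ref{thm:properties}. So $t(g)$ and $p(g)$ are well-defined functions of $V$, where $g$ is the motion from Lemma~\ref{lem:helix}.

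Consider one of the open sets $\mathcal O+\eps h$. On it, each of these functions is the composition of a continuous open map into $Q^n$ with a non-constant real analytic function on the connected manifold $Q^n$. Their level sets are therefore relatively closed and nowhere dense in $\mathcal U_0$.

It follows that $\mathcal U:=\{V\in\mathcal U_0:\ p(g)\neq0\}$ is open and dense. Removing the countably many level sets $t(g)=1+2\cos\alpha$ with $\alpha\in\pi\mathbb Q$ leaves a residual set. Lemma~\ref{lem:helix} now gives both assertions.
\end{proof}

\subsection{Perturbations of the substrate}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
Fix $U_0$ and put $V_0(x,y)=W(x,y)+U_0(x)$. We consider only potentials of the form $V=W+U$. Here $r=1$. The spaces of windows and of overlaps are flat manifolds, and $V_0$ has compact sublevel sets.

Lemmas~\ref{lem:reduced}--\ref{lem:closing}, Proposition~\ref{prop:bootstrap} and Lemma~\ref{lem:separation} hold with the same proofs, where strings are now joined after an integer translation. In the proof of \eqref{eq:string}, one closes the string by a single step to the nearest translate of $x_a$. The perturbations in these results depend only on the first overlap. So they are substrate potentials.

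In Proposition~\ref{prop:locking} we replace \eqref{eq:h} by the substrate potential
\[
h(x):=\gamma^2\chi\Bigl(\min_{j\in\Z,\,k\in\Z^m}|x-O_j-k|^2/\gamma^2\Bigr).
\]
Accordingly we put $\Psi(\xi)=\Phi(\xi)+\eps|\xi|_2^2$. The proof that $V+\eps h$ crystallizes is then unchanged, except that \eqref{eq:lower} needs an argument.

Let $w=(x,y)$. Estimate \eqref{eq:lower} is clear if $\tV(w)\ge1$. It is also clear if $x$ has distance at least $\gamma/4$ from all points $O_j+k$. Otherwise $w\in K$, and after an integer translation $h(x)=|x-O_a|^2\le\gamma^2/16$ for some $a$. For $y'\in\{y,O_{a+1}\}$ consider
\[
F_{y'}(z):=\tV(O_{a-1},z)+\tV(z,y')\ge0 .
\]
The terms $u(z)$ cancel. So $F_{y'}$ is $C^2$, and its first and second derivatives are bounded by $C$ on the unit ball about $x$. Since $F_{y'}$ is nonnegative, $|\nabla F_{y'}(x)|^2\le CF_{y'}(x)$. By Lemma~\ref{lem:quadratic},
\[
\tV(O_{a-1},x)+\tV(x,O_{a+1})\le C\bigl(c_V(O)+h(x)\bigr).
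\]
The substrate potential drops out of the difference of the two gradients. We thus obtain
\begin{align*}
|\partial_1W(x,y)-\partial_1W(x,O_{a+1})|^2&=|\nabla F_y(x)-\nabla F_{O_{a+1}}(x)|^2\\
&\le C\bigl(\tV(w)+h(x)+c_V(O)\bigr).
\end{align*}
By the third hypothesis and compactness, the left hand side is at least $C^{-1}|y-O_{a+1}|^2$. Hence $d(w,O)^2\le C(\tV(w)+h(x)+c_V(O))$. Since $\eps<1$ and $c_V(O)<\eta\gamma^2$, this gives \eqref{eq:lower}.

The proof of Theorem~\ref{thm:general} now yields nonempty open sets of crystallizing substrate potentials arbitrarily close to $U_0$.
\end{proof}

\end{document}
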